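\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\lag}{\mathcal{L}ag}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\msc}{\mathscr{C}}
\newcommand{\dint}{d_{\mathrm{int}}}
\newcommand{\dret}{d_{\textnormal{r-int}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Cone}{\operatorname{Cone}}

\begin{document}
\title{Split-generation implies approximability for Lagrangian submanifolds}
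\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ambrosioni, Biran and Cornea introduced categorical approximability for spaces of Lagrangian submanifolds and proved it in three cases. We show that it is a general phenomenon. A set of monotone, weakly exact or exact Lagrangians is retract approximable if and only if finitely many Lagrangians split-generate it in the ordinary, unfiltered Fukaya category. Every Hamiltonian isotopy class is approximable without retracts. In dimension $2n$, accuracy $\epsilon$ is reached with $O(\epsilon^{-n})$ Lagrangians. Applications include projective spaces, closed surfaces and Weinstein domains.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview of results}
Let $(M^{2n},\omega)$ be a connected symplectic manifold. Throughout, $\lag(M)$ is one of the following classes of closed connected Lagrangian submanifolds.
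\begin{itemize}
\item[(mon)] $M$ is closed. The Lagrangians are monotone, of minimal Maslov number at least $2$, with a fixed monotonicity constant and a fixed Maslov-$2$ disk count $\mathbf d$.
\item[(wex)] $M$ is closed and the Lagrangians are weakly exact.
\item[(ex)] $M$ is a Liouville domain. The Lagrangians are exact and lie in its interior.
\end{itemize}
A choice $p$ of perturbation data, of size $\nu(p)>0$, gives a filtered Fukaya category $\A_p$ \cite{Amb} and a triangulated persistence category (TPC) $\msc_p=PD(\A_p)$ \cite{BCZ,ABC}. Our coefficients are the Novikov field $\Lambda$ over $\mathbb Z_2$, and the categories may be graded or ungraded. The objects of $\msc_p$ carry the interleaving distance $\dint$ and its retract version $\dret$. We write $\langle\F\rangle$ for the triangulated subcategory generated by a family $\F$.

\begin{dfn}
A finite family $\F\subset\lag(M)$ \emph{$\epsilon$-approximates} a set $\LL\subset\lag(M)$ if there is $\nu_0>0$ such that
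\[
\dint(L,\langle\F\rangle)<\epsilon\ \text{ in }\msc_p\qquad\text{for all }L\in\LL\text{ and all $p$ with }\nu(p)<\nu_0 .
\]
The set $\LL$ is \emph{approximable} if such a family exists for every $\epsilon>0$. Replacing $\dint$ by $\dret$ defines \emph{retract approximability}.
\end{dfn}

These are Definitions 2.5.7 and 2.5.8 of \cite{ABC}, with the approximating objects required to be Lagrangians. By \cite[\S3.7.1, \S4.4]{ABC} they imply TPC (retract) approximability for the limit interleaving metric, which is the metric used in Theorem 1 of that paper. The essential requirement is that one finite family serves all $L\in\LL$.

Ambrosioni, Biran and Cornea \cite[Theorem 1]{ABC} prove that closed exact Lagrangians in a cotangent disk bundle are approximable by the modules of fibers. They also prove that equators on $S^2$ and non-contractible curves on $\mathbb T^2$ are retract approximable. Guillermou, Viterbo and Zhang \cite{GVZ} give a sheaf-theoretic proof for cotangent bundles. To our knowledge these are the only known cases, and each proof uses the particular geometry at hand.

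Say that $\B$ \emph{split-generates} $\LL$ if, once filtrations are forgotten, every $L\in\LL$ is a retract of an iterated cone of members of $\B$. This condition has no metric content. Our main result is that nothing more is needed.

\begin{mainthm}\label{main}
Let $\LL\subset\lag(M)$. In case \textup{(ex)} assume that the members of $\LL$ lie in a fixed compact subset of the interior of $M$.
\begin{itemize}
\item[i.] $\LL$ is retract approximable if and only if it is split-generated by a finite family $\B\subset\lag(M)$. In that case, for any $K\in\lag(M)$ and $\epsilon\in(0,1)$, the approximating family can be taken to be $\B$ together with $O(\epsilon^{-n})$ Hamiltonian images of $K$.
\item[ii.] If $\LL$ is contained in a Hamiltonian isotopy class, then $\LL$ is approximable, without retracts, by $O(\epsilon^{-n})$ members of that class.
\end{itemize}
\end{mainthm}

Point ii assumes nothing about the Floer homology or the spectral diameter of the class. Point i turns every split-generation theorem into an approximability theorem. Here are some instances, in the ungraded setting.

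\begin{cor}\label{examples}\leavevmode
\begin{itemize}
\item[i.] The equators on $S^2$ are approximable without retracts.
\item[ii.] Let $M$ be a closed monotone toric manifold of minimal Chern number at least $2$, for instance $\mathbb CP^n$. The class of all monotone Lagrangians with $\mathbf d=0$ is retract approximable by Hamiltonian images of the real locus.
\item[iii.] On every closed oriented surface of positive genus, the non-contractible embedded curves are retract approximable.
\item[iv.] Every Weinstein domain $W$ of dimension at least $4$ embeds exactly in a Liouville domain $E$ in which the set of all closed exact Lagrangians of $W$ is retract approximable by Lagrangian spheres.
\end{itemize}
\end{cor}

\begin{rem}
a. Point i of the corollary removes the retracts from \cite[Theorem 1 ii]{ABC}; it also holds with gradings. Point iii extends \cite[Theorem 1 iii]{ABC} to higher genus. Point iv extends \cite[Corollary 3.7.4 a]{ABC}, the ambient form of \cite[Theorem 1 i]{ABC}, from cotangent bundles to Weinstein domains.

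b. We only use closed Lagrangians as generators, so we do not recover the statement of \cite{ABC,GVZ} about fibers. We do not claim that the exponent $n$ is optimal.
\end{rem}

\subsection{Main ingredients and earlier work}
The proof has three parts. The first is a Nakayama argument. Modulo $\langle\F\rangle$, a split-generated Lagrangian is a torsion object. It is therefore enough to show that $T^\epsilon\id_L$ becomes divisible by $T^\hbar$ for one fixed $\hbar>\epsilon$, however small. Thus only curves of small area matter. The second part shows that, modulo $T^\hbar$, the diagonal in $M\times M^-$ is approximated by products of Hamiltonian images of any given Lagrangian. This is a local statement about a single object, and it is the source of the uniformity in $L$. The third part cancels retracts along a path of Lagrangians.

Several ideas are borrowed. Deducing generation from a resolution of the diagonal is Beilinson's method, used for Fukaya categories by Abouzaid--Smith \cite{AbS} and Ganatra \cite{Ga}. The bar complex criterion is due to Abouzaid \cite{Ab}, and its filtered form to \cite{ABC}. Freezing a variable over small balls, as in \S\ref{s:prod}, is modelled on the \v Cech argument of \cite{GVZ}. Proposition \ref{orth} is an elementary relative of Tamarkin's separation theorem \cite{Ta} and of Varolgunes' Mayer--Vietoris property \cite{Va}; see \cite{AGV} for Fukaya categories with supports over the Novikov ring. Lemma \ref{cancel} is a quantitative form of an argument of Thomason \cite{Th}.

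\subsection{Structure of the paper}
Section \ref{s:alg} contains the algebra. Section \ref{s:floer} sets up Floer theory at small energy. The diagonal is approximated in \S\ref{s:diag}. Theorem \ref{main} is proved in \S\ref{s:proof} and Corollary \ref{examples} in \S\ref{s:cor}.

\section{Filtered Fukaya categories and Nakayama's lemma}\label{s:alg}
This section recalls what we use from \cite{Amb,ABC} and proves two algebraic lemmas.

\subsection{Conventions}
Let $\Lambda_0\subset\Lambda$ be the Novikov ring and $T$ the Novikov variable. We use the following facts; see \cite[\S2.6, \S3.7.1, \S4.2.2]{ABC}.
\begin{itemize}
\item[(A1)] $\A_p$ is strictly unital, with units $e_L$. Each $\A_p(L,L')$ has a finite basis of Hamiltonian chords (of Morse critical points if $L=L'$) with actions in $[0,\nu(p)]$. Multiplication by $T^a$ lowers action by $a$. The operations count clusters, that is, perturbed polygons and disks joined by Morse edges, with weight $T^{\mathrm{area}}$. They do not raise action.
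\item[(A2)] If $\nu(p')<\nu(p)/2$, there is a strictly unital $A_\infty$-functor $\mathcal H:\A_{p'}\to\A_p$ which is the identity on objects and whose $d$-th term raises action by at most $2d\nu(p)$. It is a quasi-equivalence over $\Lambda$, so split-generation does not depend on $p$.
\item[(A3)] If a Hamiltonian isotopy of Hofer length $\ell$ takes $L$ to $L'$, then $\dint(L,L')\le\ell+C_0\nu(p)$, with $C_0$ universal.
\end{itemize}

The level $0$ category $\msc_p^0$ is triangulated and $\Lambda_0$-linear. Multiplication by $T^r$ identifies the shift $\Sigma^rY$ with $Y$, and the persistence maps become multiplication by powers of $T$. In any $\Lambda_0$-linear triangulated category, write $Y\sim_aY'$ if there are maps $Y\to Y'\to Y$ whose two composites both equal $T^a\id$. Then
\begin{align*}
2\dint(Y,Y')&=\inf\{a: Y\sim_aY'\},\\
2\dret(Y,Y')&=\inf\{a: T^a\id_Y\text{ factors through }Y'\}.
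\end{align*}
We use two standard properties of the Verdier quotient by a triangulated subcategory $\mathcal S$ \cite{Ne}. A morphism vanishes in the quotient exactly when it factors through an object of $\mathcal S$. If $\hom(Y,\mathcal S)=0$, then $\hom(Y,-)$ is unchanged by passing to the quotient.

\subsection{The bar complex}
Let $\A_p^0$ be the part of $\A_p$ of action $\le0$. For $L\in\lag(M)$ and a finite family $\F$ put
\[
\Q_p(L;\F)=\A_p^0(L,L)\oplus\bigoplus_{j\ge0}\ \bigoplus_{F_0,\dots,F_j\in\F}\A_p^0(L,F_0)\otimes\dots\otimes\A_p^0(F_j,L).
\]
This is a free $\Lambda_0$-module. Its differential $d$ applies an operation $\mu_i$ to a subword in all possible ways, the whole word included. The product $x\star y$ concatenates two words and applies an operation to a subword meeting both, in all possible ways. It satisfies the Leibniz rule, and $x\star e_L=x$. By \cite[Proposition 4.2.1]{ABC},
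\begin{equation}\label{crit}
T^ae_L\text{ is a boundary in }\Q_p(L;\F)\ \Longrightarrow\ \dret(L,\langle\F\rangle)\le a/2 .
\end{equation}

Conversely, let $(C,\delta)$ be a twisted complex over $\F$ with $m$ \emph{layers}: $C=C_1\oplus\dots\oplus C_m$, each $C_i$ is a direct sum of members of $\F$, and $\delta$ is strictly triangular. Suppose that $x:L\to C$ and $y:C\to L$ are closed and that $\mu_2^{Tw}(x,y)=z+\mu_1z'$. Put
\begin{equation}\label{trace}
\xi=z'+\sum x_{i_0}\otimes\delta_{i_0i_1}\otimes\dots\otimes\delta_{i_{j-1}i_j}\otimes y_{i_j}.
\end{equation}
Then $d\xi=z$, and the words in $\xi$ have length at most $m+1$. Indeed, the terms of $d\xi$ that contract neither $x$ nor $y$ cancel by the Maurer--Cartan equation, and those that contract exactly one of them cancel by closedness.

\begin{lem}\label{nak}
Suppose that $\F$ split-generates $L$, and that $T^ae_L=d\xi+T^\hbar g$ in $\Q_p(L;\F)$ with $a<\hbar$. Then $\dret(L,\langle\F\rangle)\le a/2$.
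\end{lem}
\begin{proof}
Let $H$ be the homology of $\Q_p(L;\F)$. Applying \eqref{trace} over $\Lambda$ and clearing denominators, we find that $T^be_L$ is a boundary for some $b$. Multiplying by cycles gives $T^bH=0$. The chain $g$ is a cycle, since the complex is torsion-free. Every cycle $z$ satisfies $T^az=d(z\star\xi)+T^\hbar z\star g$. Hence $T^aH\subset T^{\hbar-a}\,T^aH$, and iteration gives $T^aH=0$. Now apply \eqref{crit}.
\end{proof}

\subsection{Cancelling retracts}
\begin{lem}\label{cancel}
Let $\mathcal S$ be a triangulated subcategory of a $\Lambda_0$-linear triangulated category. Suppose that $L_0\in\mathcal S$, that $L_{i-1}\sim_aL_i$ for $1\le i\le m$, and that each $T^a\id_{L_i}$ factors through an object of $\mathcal S$. Then $L_m\sim_{36a}S'$ for some $S'\in\mathcal S$.
\end{lem}
\begin{proof}
The long exact sequences give two facts. If $\phi$ is one of the maps realizing $Y\sim_bY'$, then $T^{2b}$ kills $\Cone(\phi)$. If $T^b$ kills the cone of $\phi:Y\to Y'$, then $\phi$ has a left and a right inverse up to $T^b$; these agree after multiplication by $T^b$, so $Y\sim_{2b}Y'$.

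Put $A=L_1\oplus\dots\oplus L_m$ and $A'=L_0\oplus\dots\oplus L_{m-1}$. Choose $S\in\mathcal S$ and maps $i:A\to S$, $\pi:S\to A$ with $\pi i=T^a$. Let $q:S\to B$ be the cone of $i$. The octahedral axiom for $S\xrightarrow{(\pi,q)}A\oplus B\to B$ identifies $\Cone(\pi,q)$ with $\Cone(T^a\id_A)$. Thus $S\sim_{4a}A\oplus B$, and
\[
S\oplus L_0\ \sim_{4a}\ A\oplus B\oplus L_0=A'\oplus B\oplus L_m\ \sim_a\ A\oplus B\oplus L_m\ \sim_{4a}\ S\oplus L_m .
\]
So there is $\phi:S\oplus L_m\to S\oplus L_0$ whose cone is killed by $T^{18a}$. The object $S'=\Cone(\phi|_S)$ lies in $\mathcal S$. The octahedral axiom gives a triangle $L_m\to S'\to\Cone(\phi)$, whence $L_m\sim_{36a}S'$.
\end{proof}

\section{Floer theory at small energy}\label{s:floer}
Here we discard all curves of large area and let the perturbations tend to zero. The main result is Proposition \ref{orth}. From now until \S\ref{s:end} we ignore gradings, so the translation functor is the identity.

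\subsection{The truncated categories}\label{s:trunc}
Consider a symplectic manifold $Y$, a compatible almost complex structure $J$, and a set of closed Lagrangians, called objects. We need two cases. One is $Y=M$, with the cluster model of \cite{Amb}. In the other $Y$ is closed and we use Seidel's model \cite[\S8--9]{Se}, in which every pair has Hamiltonian Floer data. Fix $\hbar>0$ such that:
\begin{itemize}
\item[(H)] For $J'$ in a fixed neighborhood of $J$, there is no non-constant $J'$-holomorphic sphere, and no non-constant $J'$-holomorphic disk with boundary on an object, of area $\le3\hbar$.
\end{itemize}

Take a sequence, indexed by $k\in\mathbb N$, of regular consistent perturbation data with almost complex structures in that neighborhood. We call it \emph{vanishing} if, for each fixed tuple of objects and uniformly over the moduli space of domains, the Hamiltonian terms tend to $0$ and the almost complex structures tend to $J$ in $C^\infty$, and the curvature integrals tend to $0$. Such sequences are built by the usual induction, since regularity needs only arbitrarily small perturbations. For $M$ we take a vanishing sequence $p_k$ of data as in \cite{Amb}, with $\nu(p_k)\to0$. This is possible because the Hamiltonian terms there are cut-off copies of the Floer Hamiltonians, up to arbitrarily small corrections \cite[\S4.2.2]{ABC}. In case (ex) the Hamiltonian vector fields vanish near $\partial M$, where all almost complex structures equal $J$ and are of contact type.

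We write $o(1)$ for a quantity that tends to $0$ as $k\to\infty$ with the Lagrangians fixed. Chords have action $o(1)$, and a polygon $u$ has energy $\omega(u)+o(1)$. Let $\val(x)$ be the least exponent of $T$ occurring in a Floer chain $x$. Define
\[
\E_Y(P,P')=\frac{\{(x_k)_k:\ x_k\in CF(P,P';k),\ \liminf\val(x_k)\ge0\}}{\{(x_k)_k:\ \liminf\val(x_k)\ge\hbar\}} .
\]
Define $\mu_d$ termwise, counting the rigid curves of area $<2\hbar$. This is well defined because all areas are $\ge-o(1)$. By (H) there is no bubbling in this range, so the $A_\infty$-relations hold.

For the same reason, the standard constructions (units, continuation maps and the homotopies between them) work in $\E_Y$ whenever each curve is weighted by $T^E$ with $E\ge\text{energy}-o(1)$. In particular $\E_Y$ is cohomologically unital. The cohomology category $\D_Y$ of its twisted complexes is therefore triangulated \cite[\S3]{Se}.

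Everything is linear over the ring $R$ formed in the same way from sequences in $\Lambda$. This is a $\Lambda_0$-algebra in which $T^\hbar=0$. If $P$ and $P'$ are transverse, $\E_Y(P,P')$ is the free $R$-module on $P\cap P'$.

\begin{lem}\label{almost}
A morphism $x$ of $\D_Y$ with $T^\sigma x=0$ for all $\sigma>0$ is zero.
\end{lem}
\begin{proof}
For each $j$ there is a sequence $(y^j_k)_k$ such that, for large $k$, $\val(y_k^j)\ge-1/j$ and $\val(T^{1/j}x_k+\mu_1y_k^j)\ge\hbar-1/j$. Choose $j(k)\to\infty$ so slowly that both inequalities hold for $j=j(k)$ and all large $k$. Then $y_k=T^{-1/j(k)}y_k^{j(k)}$ is a primitive of $x$.
\end{proof}

\subsection{Graphs and continuation morphisms}
Let $P\subset Y$ be a closed Lagrangian. Fix a fiberwise norm on $T^*P$ whose disk bundle of radius $2$ is identified with a Weinstein neighborhood of $P$, with projection $\pi$. Call $f\in C^\infty(P)$ \emph{small} if $|df|<1$, and let $P_f$ be the graph of $\pm df$, the sign being fixed below. Assume that all these graphs are objects. They satisfy (H) for one common $\hbar$. Indeed, by exactness a non-constant disk on $P_f$ must leave the Weinstein neighborhood, and the monotonicity lemma \cite{Sik} then bounds its area from below.

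Let $f\le g$ be small. Count disks $u$ with one output puncture whose boundary condition moves monotonically through the graphs $P_{f+\theta(g-f)}$, $\theta\in[0,1]$; see \cite[\S8]{Se} for moving boundary conditions. Use the weight $T^{E(u)}$, where
\[
E(u)=\omega(u)+\int_\partial(g-f)(\pi\circ u)\,d\theta\ \ge\ \text{energy}(u)-o(1).
\]
The sign in the definition of $P_f$ is the one that makes $E$ a homotopy invariant. If $u$ lies in the Weinstein neighborhood and its output chord starts over $z\in P$, Stokes' theorem gives
\begin{equation}\label{weight}
E(u)=(g-f)(z)+o(1).
\end{equation}
The count defines the continuation morphism $c_{f,g}:P_f\to P_g$ in $\D_Y$. Monotone paths of small functions form a convex set, so gluing gives
\[
c_{g,h}\circ c_{f,g}=c_{f,h},\qquad c_{f,f+a}=T^a\id\quad\text{for constants }a\ge0 .
\]
In particular $P_f\sim_aP_g$ whenever $f\le g\le f+a$.

\begin{lem}\label{low}
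Let $g$ and $g+\beta$ be small, with $\beta\ge0$. Let $N$ be an object transverse to $P_g$ and $P_{g+\beta}$, such that no point of $N\cap P_g$ lies over the frontier of $\{\beta>0\}$. There is $\eta>0$ such that the following hold modulo $T^\eta$.

The differentials of $\E_Y(N,P_g)$ and $\E_Y(N,P_{g+\beta})$ vanish. Composition with $c_{g,g+\beta}$ sends an intersection point $z$ to a unit multiple of itself if $\beta(\pi z)=0$, and to $0$ otherwise. The same holds for the map $\E_Y(P_{g+\beta},N)\to\E_Y(P_g,N)$.
\end{lem}
\begin{proof}
By transversality and Gromov compactness, non-trivial Floer strips have area bounded below, uniformly for large $k$. This proves the first claim.

Composition with $c_{g,g+\beta}$ is chain homotopic to the continuation map, and hence equal to it modulo $T^\eta$. That map counts strips with one side on $N$ and the other on the moving graph, weighted by $E(u)$. Consider solutions with $k\to\infty$ and $E\to0$. A subsequence converges to an unperturbed solution with $E=0$. Both terms of $E$ are non-negative for such a solution, so it is constant at a point $z$ with $\beta(\pi z)=0$.

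Near $z$ the boundary condition does not move, so the constant strip is regular. For large $k$ it therefore deforms to exactly one solution, of weight $o(1)$. All other solutions have weight at least some fixed $\eta>0$. The proof for the other map is identical.
\end{proof}

\subsection{Orthogonality}
For $\alpha\ge0$ with $f$ and $f+\alpha$ small, put $Z(f,\alpha)=\Cone(c_{f,f+\alpha})$.

\begin{prop}\label{orth}
If $\alpha,\beta\ge0$ have disjoint supports, then
\[
\hom_{\D_Y}(Z(f,\alpha),Z(g,\beta))=0 .
\]
Hence every morphism $P_f\to Z(g,\beta)$ factors through $c_{f,f+\alpha}$.
\end{prop}
\begin{proof}
Assume first that the four functions $g-f$, $g+\beta-f$, $g-f-\alpha$ and $g+\beta-f-\alpha$ are Morse, with no critical point on the frontier of $\{\alpha>0\}$ or of $\{\beta>0\}$.

The morphism complex is a finite free $R$-module, the total complex of a square of four Floer complexes. Grade it by position in the square, with degrees $0,1,1,2$. By Lemma \ref{low}, modulo some $T^\eta$ its differential is $D=D_1+D_2$. Here $D_1$ consists of the four continuation maps, $D_2$ is the diagonal term, and $D_i$ has degree $i$.

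The same lemma shows that $D_1$ is a direct sum over points $z\in P$. Near each $z$ one of $\alpha,\beta$ vanishes identically, so the summand at $z$ is the cone of an isomorphism. Thus $D_1$ has a contraction $h$ of degree $-1$. Lift $h$ to $R$. The null-homotopic chain map $Dh+hD$ equals $1+(D_2h+hD_2)$ modulo $T^\eta$. Both $D_2h+hD_2$ and $T^\eta$ are nilpotent, so this map is invertible. The complex is therefore acyclic.

In general, let $\sigma>0$. The two frontiers are closed and nowhere dense, so there is a generic $f'$ as above with $f\le f'\le f+\sigma$. Put $Z=Z(g,\beta)$. The map $\hom(P_{f'+\alpha},Z)\to\hom(P_{f'},Z)$ is bijective. Continuation relates it in both directions to the corresponding map for $f$, with composites $T^\sigma$. So the kernel and cokernel of the latter map are killed by $T^\sigma$, and $\hom(Z(f,\alpha),Z)$ is killed by $T^{2\sigma}$. Lemma \ref{almost} finishes the proof.
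\end{proof}

We will combine this with a formal observation. Let $c_j:Y_{j-1}\to Y_j$, $1\le j\le l$, be morphisms in a $\Lambda_0$-linear triangulated category, and let $\iota_j:Y_j\to\Cone(c_j)$ be the canonical maps. If $T^a\iota_j=0$, then $T^a\id_{Y_j}$ factors through $c_j$. Hence
\begin{equation}\label{chain}
T^a\iota_j=0\text{ for all }j\ \Longrightarrow\ T^{la}\id_{Y_l}=c_l\cdots c_1\circ g\ \text{ for some }g .
\end{equation}

\section{Approximating the diagonal}\label{s:diag}
This section is the geometric core of the paper. It involves only one fixed Lagrangian $K$, and not the set $\LL$.

\subsection{Setting and main statement}
If $M$ is closed, put $\widehat M=M_0=M_1=M$. In case (ex), let $\widehat M$ be a closed symplectic manifold containing $M$; every strong symplectic filling embeds in one \cite[Corollary 1.9]{CE}. Extend $J$ to $\widehat M$. In that case also fix a compact set $M_0$ and a compact neighborhood $M_1$ of it, both in the interior of $M$.

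Let $X=(\widehat M\times\widehat M,\omega\oplus-\omega)$, with the almost complex structure $J\oplus-J$. Let $\Delta\cong\widehat M$ be the diagonal, with a fixed Weinstein neighborhood. Fix $K\in\lag(M)$. A \emph{product} is a Lagrangian $K'\times K''$ where $K'$ and $K''$ are Hamiltonian images of $K$ in $M$.

\begin{prop}\label{diag}
There are a constant $s>0$, a small function $f:\Delta\to[0,s]$, an arbitrarily small $\hbar\le s$, and a set of objects and a vanishing sequence for $X$, with the following properties.
\begin{itemize}
\item[i.] Every point of $\Delta\cup\Delta_f$ with second coordinate in $M_0$ lies over the interior of $\{f=s\}$.
\item[ii.] For every $\epsilon\in(0,1)$ there is a family $\PP$ of $O(\epsilon^{-n})$ products such that the canonical map $\iota:\Delta_f\to\Cone(c_{0,f})$ satisfies $T^\epsilon\iota=0$ in $\D_X/\langle\PP\rangle$.
\end{itemize}
\end{prop}

When $M$ is closed we have $f=s$ and $c_{0,f}=0$. Point ii then says that $T^\epsilon\id_\Delta$ factors through an iterated cone of products.

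The proof has two steps. In \S\ref{s:prod} we approximate graphs over a product. In \S\ref{s:charts} and \S\ref{s:exc} we show that $\Delta$ coincides locally with such graphs, and that this suffices.

\subsection{Graphs over a product}\label{s:prod}
Let $P=K'\times K''$ be a product. Choose Weinstein neighborhoods of the factors in the interior of $M$, with norms coming from Riemannian metrics. Give $P$ the product neighborhood and the maximum of the two norms. The graph of a small function of the form $g_1(x)+g_2(y)$ is then again a product. The next result holds for every choice of $\hbar$ and of vanishing sequence as in \S\ref{s:floer}.

\begin{prop}\label{prod}
There are $\kappa,C>0$, depending only on the metric of $K'$, with the following property. If $|dF|<\kappa$ and $w\in(0,1)$, there is a family $\PP$ of at most $Cw^{-n}$ products such that $T^w\id_{P_F}=0$ in $\D_X/\langle\PP\rangle$.
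\end{prop}
\begin{proof}
\emph{A partition of unity.} Take a maximal $w/4$-separated set $\{x_i\}\subset K'$, and a partition of unity $\{\chi_i\}$ with $\chi_i$ supported in $B(x_i,w/2)$. There are constants $C\ge1$ and $r\in\mathbb N$, independent of $w$, for which we can arrange the following. There are at most $Cw^{-n}$ points, $|d\chi_i|\le C/w$, and the indices are colored with $r$ colors so that the functions of one color have disjoint supports. Put
\[
t=\frac{w}{4rC},\qquad\kappa=\frac1{32r^2C}.
\]
Let $h_j$ be $t$ times the sum of the $\chi_i$ of color $\le j$, and let $F_j(x,y)=F(x,y)+h_j(x)$. Then $|dh_j|\le1/4$, $F_0=F$ and $F_r=F+t$.

\emph{The products.} Choose a smooth $\ell_i$ on $K'$ with $d(\cdot,x_i)\le\ell_i\le d(\cdot,x_i)+w$ and $|d\ell_i|\le2$. If $i$ has color $j$, put
\[
G_i(x,y)=F(x_i,y)+\kappa\,\ell_i(x)+h_j(x).
\]
This function is small and its graph is a product. Let $\PP$ consist of these graphs.

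We have $G_i-F_j\ge0$ everywhere, and $G_i-F_j\le3\kappa w$ on $B(x_i,w)\times K''$. Choose a smooth $\rho$ which vanishes on a neighborhood of $(-\infty,3\kappa w]$ and satisfies $0\le\rho'\le1$ and $b-4\kappa w\le\rho(b)\le b$ for $b\ge0$. Put
\[
\alpha_i=\rho(G_i-F_j),\qquad G_i'=F_j+\alpha_i .
\]
The supports of $\alpha_i$ and $\chi_i$ are disjoint. The function $G_i'$ is small, since $dG'_i$ is pointwise a convex combination of $dF_j$ and $dG_i$. Also $G_i'\le G_i\le G_i'+4\kappa w$. Hence $T^{4\kappa w}$ kills $P_{G_i'}$ in $\D_X/\langle\PP\rangle$.

\emph{One color.} Add the functions $t\chi_i$ of color $j$ to $F_{j-1}$ one at a time. This exhibits $\Cone(c_{F_{j-1},F_j})$ as an iterated extension of objects $Z_i=Z(g_i,t\chi_i)$. They are pairwise orthogonal by Proposition \ref{orth}, so the cone is $\bigoplus Z_i$.

By the same proposition, the component $P_{F_j}\to Z_i$ of the canonical map $\iota_j$ factors through $P_{G_i'}$. Each component is thus killed by $T^{4\kappa w}$ in the quotient, and so is $\iota_j$.

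\emph{All colors.} We have $4r\kappa w=t/2$ and $c_{F_0,F_r}=T^t\id$. By \eqref{chain}, $T^{t/2}\id_{P_F}=T^tg$ in the quotient, for some endomorphism $g$. Iterating, $T^{t/2}\id=T^{(b+1)t/2}g^b$ for all $b\in\mathbb N$. This vanishes for large $b$ because $T^\hbar=0$. Finally $t/2\le w$.
\end{proof}

Call a graph $P_F$ with $|dF|<\kappa$ \emph{almost split}. This property is stable under Hamiltonian isotopies that are $C^1$-small.

\subsection{Charts on the diagonal}\label{s:charts}
Let $z\in M_1$. Choose a Hamiltonian image $K'$ of $K$ through $z$, with a Weinstein neighborhood, and let $V\subset T_zM$ be the tangent space to the fiber. Choose a Hamiltonian diffeomorphism $\psi$ fixing $z$ with $d\psi(V)\cap V=0$. Give $K''=\psi(K')$ the transported neighborhood.

At $(z,z)$ the diagonal is transverse to $V\times d\psi(V)$. Near that point it is therefore the graph of a function $F_0$, defined on an open subset of $K'\times K''$, with $F_0(z,z)=0$ and $dF_0(z,z)=0$. Cutting $F_0$ off at scale $b$ gives a global function $F$ with $|dF|=O(b)$. For small $b$ we obtain an almost split Lagrangian containing a neighborhood of $(z,z)$ in $\Delta$.

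By compactness there are closed smooth disks $D_j\subset\operatorname{int}\widehat D_j\subset\Delta$, $1\le j\le l$, and almost split Lagrangians $Q_j\supset\widehat D_j$, such that the interiors of the $D_j$ cover $M_1$. Choose:
\begin{itemize}
\item[-] functions $\chi_j\ge0$ supported in $\operatorname{int}D_j$, with $\sum\chi_j\le1$ and equality on $M_1$;
\item[-] $C^2$-small functions $\beta_j\ge0$ with zero set $D_j$ and with $d\beta_j\ne0$ along $\partial\widehat D_j$.
\end{itemize}
For $s>0$ put $f_j=s(\chi_1+\dots+\chi_j)$, $f_0=0$ and $f=f_l$. Let $\varphi_j$ be the Hamiltonian diffeomorphism of $X$ obtained by cutting off the fiberwise translation that takes $\Delta$ to $\Delta_{f_j+\beta_j}$. Put
\[
P''_j=\varphi_j(\Delta)=\Delta_{f_j+\beta_j},\qquad P_j'=\varphi_j(Q_j),\qquad S_j=\varphi_j(\partial\widehat D_j).
\]
Thus $P_j'$ and $P_j''$ share the disk $\varphi_j(\widehat D_j)$, which is bounded by $S_j$.

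Taking first the $\beta_j$ and then $s$ small enough, we arrange three things. Each $P'_j$ is almost split. Point i of Proposition \ref{diag} holds. All the $\Delta_{f_i}$ lie in an open set $U$ whose closure is contained in the open unit disk bundle of $\Delta$ and misses every $S_j$. After a small perturbation of $P_j'$ away from the shared disk, it differs from the other Lagrangians just introduced.

The objects of $\E_X$ are the small graphs over $\Delta$ and over the $l$ products underlying the $Q_j$. We impose two conditions on the vanishing sequence. They concern the tuples made of copies of the $\Delta_{f_i}$ and at most one entry equal to some $P_j'$ or $P_j''$.
\begin{itemize}
\item[(P1)] For these tuples, and for the disks defining $c_{f_j,f_j+\beta_j}$, the perturbations are supported in $U$.
\item[(P2)] For a tuple made of $P_j'$ and copies of $\Delta_{f_{j-1}}$ and $\Delta_{f_j}$, the data are those of the tuple with $P''_j$ in place of $P_j'$.
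\end{itemize}
These conditions are compatible with consistency. They are compatible with regularity because all the curves concerned meet $U$, and because (P2) only asks that finitely many generic conditions hold at once.

By (P1) these curves are $J$-holomorphic outside $U$, so the monotonicity lemma \cite{Sik} applies there. We can therefore choose $\hbar\le s$, independently of the vanishing sequence and as small as we wish, so that (H) holds, $\beta_j\ge\hbar$ outside $\widehat D_j$, and the following hold for curves of energy $<3\hbar$.
\begin{itemize}
\item[(C1)] For a polygon as in (P1), the side on $P_j'$ or $P_j''$ does not meet $S_j$.
\item[(C2)] A disk defining $c_{f_j,f_j+\beta_j}$ stays in the Weinstein neighborhood of $\Delta$.
\end{itemize}

\subsection{Excision}\label{s:exc}
\begin{lem}\label{exc}
The canonical map $\iota_j:\Delta_{f_j}\to Z=\Cone(c_{f_{j-1},f_j})$ factors through $P_j'$ in $\D_X$.
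\end{lem}
\begin{proof}
The supports of $\beta_j$ and $\chi_j$ are disjoint. By Proposition \ref{orth}, $\iota_j=b\circ c$ with $c=c_{f_j,f_j+\beta_j}$ and some $b:P_j''\to Z$.

Consider the chords between $P_j''$ or $P'_j$ on one side and $\Delta_{f_{j-1}}$ or $\Delta_{f_j}$ on the other. Call such a chord \emph{inner} if it has an end on the shared disk, and \emph{outer} otherwise. By (P2), the inner chords for $P_j'$ and $P_j''$ are the same.

Now consider the complexes $\E_X(\Delta_{f_j},P_j'')$ and $\E_X(P_j'',Z)$ and their composition into $\E_X(\Delta_{f_j},Z)$. The differentials and the composition count polygons with exactly one side on $P''_j$. By (C1), the chords at the two ends of that side are both inner or both outer. So each complex is the direct sum of an inner and an outer subcomplex, and inner elements compose to zero with outer ones. The same holds for $P'_j$.

In the inner case the side stays in the shared disk. By (P2), the polygons for $P_j'$ and $P_j''$ are then identical. Thus the inner complexes, and their composition, agree for $P_j'$ and $P_j''$.

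By (C2) and \eqref{weight}, each outer chord occurs in $c$ with valuation at least $\hbar-o(1)$. So $c$ is inner, and $\iota_j=b_{\mathrm{in}}\circ c$, where $b_{\mathrm{in}}$ is the inner part of $b$. Reading $c$ and $b_{\mathrm{in}}$ as cycles for $P_j'$ gives the factorization.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diag}]
Point i has been arranged. Apply Proposition \ref{prod} to each $P_j'$ with $w=\epsilon/l$, and let $\PP$ be the union of the $l$ families. By Lemma \ref{exc}, $T^w\iota_j=0$ in $\D_X/\langle\PP\rangle$ for all $j$. By \eqref{chain}, $T^\epsilon\id_{\Delta_f}$ factors through $c_{0,f}$ in the quotient. Hence $T^\epsilon\iota=0$.
\end{proof}

\section{From the diagonal to all Lagrangians}\label{s:proof}
We now transfer Proposition \ref{diag} to $M$ and prove Theorem \ref{main}.

\subsection{The key statement}
Keep $K$ and $M_0$ as above. The following result requires no generation hypothesis.

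\begin{thm}\label{key}
There is $\hbar>0$ such that, for every $\epsilon\in(0,1)$, there are a family $\F$ of $O(\epsilon^{-n})$ Hamiltonian images of $K$ and $\nu_0>0$ with the following property. Let $\nu(p)<\nu_0$, and let $L\in\lag(M)$ lie in $M_0$ and be transverse to the members of $\F$. Then
\[
T^\epsilon e_L=d\xi+T^\hbar g\qquad\text{for some }\xi,g\in\Q_p(L;\F).
\]
\end{thm}

Choose $\hbar$ in Proposition \ref{diag} so small that (H) holds in $\widehat M$ for all members of $\lag(M)$. This is possible in case (mon) because disk areas are multiples of a fixed constant, and in case (wex) because there are no disks. In case (ex), a non-constant disk must cross a fixed collar outside $M$, which costs a definite area. In that case we also require that no curve of energy $<3\hbar$, with boundary and perturbations inside $M$, crosses this collar. By the maximum principle such curves then lie in $M$.

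Apply Proposition \ref{diag} with $\epsilon/2$. We obtain $\PP$ and a factorization in $\D_X$ of $T^{\epsilon/2}\iota$ through an iterated cone $C$ of $m$ members of $\PP$, repetitions allowed. Let $\F$ consist of all factors of members of $\PP$. Neither $\F$ nor $m$ depends on $L$.

\subsection{A category containing both $M$ and $X$}
Fix $L$ as in Theorem \ref{key}. We define an $A_\infty$-category $\G$ containing $\E_M$ and $\E_X$ as full subcategories. For $N\in\lag(M)$ and an object $P$ of $\E_X$, put $\G(P,N)=0$, and form $\G(N,P)$ from the complexes $CF(N\times L,P)$ as in \S\ref{s:trunc}. The operations come from the quilted strips of \cite{Ma,Ga}, with one boundary label kept equal to $L$. We describe them.

For a tuple $(N_0,\dots,N_i,P_0,\dots,P_j)$ use the cluster domains of $\mu_{i+j+1}$, treating the $P$'s as distinct from one another and from the $N$'s. Components and edges with only $N$-labels map to $M$ and carry the data $p_k$. Components with only $P$-labels map to $X$ and carry the data of \S\ref{s:charts}.

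A component with labels of both kinds is a strip, with the $N$-labels below and the $P$-labels above. It maps to $X$ by a pair $(u_1,u_2)$, with boundary conditions $N_*\times L$ and $P_*$. Along the lower boundary and near the lower special points its data are split, and the second factor is unperturbed. At a lower special point, $u_1$ converges to a chord or meets a Morse edge as in $\A_{p_k}$, while $u_2$ extends smoothly. We choose these data inductively so that they are consistent, regular and vanishing, and we count curves of area $<2\hbar$.

By (H) there are no bubbles. When lower special points collide, the restriction of $u_2$ to the new component is a $J$-holomorphic disk on $L$ of area $<3\hbar$. It is constant, hence regular, and what remains is a curve for $\A_{p_k}$. All other degenerations are the usual ones. So the $A_\infty$-relations hold. The units act by continuation maps homotopic to the identity, so $\G$ is cohomologically unital.

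We make special choices for two kinds of tuples with $j=0$. Each kind is closed under degeneration.
\begin{itemize}
\item[-] If $P_0=\Delta$, fold regular data on a strip in $\widehat M$, with boundary on the $N_*$ and on $L$, along its middle line. We take the data unperturbed near that line.
\item[-] If $P_0=K'\times K''\in\PP$, use split data. On the second factor take regular translation-invariant data with no Hamiltonian term, which is possible as $L$ is transverse to $K''$.
\end{itemize}

Let $\D_\G$ be the cohomology category of twisted complexes over $\G$. Let $\mathcal N$ be the triangulated subcategory of objects $Y$ with $\hom(N,Y)=0$ for all $N\in\lag(M)$. The functor $\D_M\to\D_\G/\mathcal N$ is fully faithful. A morphism becomes invertible in $\D_\G/\mathcal N$ if it induces isomorphisms on all $\hom(N,-)$.

\begin{lem}\label{ident}
The following hold in $\D_\G/\mathcal N$.
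\begin{itemize}
\item[a.] $\Delta\cong L$.
\item[b.] Each $K'\times K''\in\PP$ is isomorphic to a twisted complex over $\{K'\}$ with two layers.
\item[c.] $c_{f,s}:\Delta_f\to\Delta$ is invertible.
\end{itemize}
\end{lem}
\begin{proof}
a. Unfolding identifies $\G(-,\Delta)$ with the Floer module $CF(-,L)$, computed with other vanishing data. The unit gives a cycle $e\in\G(L,\Delta)$. The map $\mu_2(-,e):\E_M(N,L)\to\G(N,\Delta)$ is the usual comparison map between two choices of data, so it is a quasi-isomorphism.

b. Let $V_k$ be the full Floer complex of $(L,K'')$ in $(M,-\omega)$ over $\Lambda_0$. It is a complex because both Lagrangians belong to $\lag(M)$. It is finite free over a valuation ring, so it is a direct sum of pieces of rank one and of pieces $\Lambda_0\xrightarrow{\lambda}\Lambda_0$. Allowing $\lambda=0$, we can take the number of pieces of each kind independent of $k$. The resulting complex $V$ over $R$ then has the same form.

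With split data, a rigid curve with at least one lower input has $u_2$ constant. Hence $\G(-,K'\times K'')=\mathcal M\otimes V$ as a module, where $\mathcal M$ is $CF(-,K')$ computed with other vanishing data. As in a, there is a cycle $e\in\mathcal M(K')$ for which $\mu_2(-,e)$ is a quasi-isomorphism. Choose $y$ with $\mu_2(e_{K'},e)=e+\mu_1y$.

A piece of rank one, with generator $v$, gives the closed morphism $e\otimes v:K'\to K'\times K''$. A piece with $dv=\lambda v'$ gives the closed morphism
\[
(e\otimes v+\lambda y\otimes v',\ e\otimes v'):\Cone(\lambda e_{K'})\to K'\times K''.
\]
On $\G(N,-)$ the sum of these morphisms induces a triangular map with diagonal entries $\mu_2(-,e)$. It is therefore a quasi-isomorphism.

c. Suppose first that $N$ is transverse to $L$. By Proposition \ref{diag} i, the Lagrangian $N\times L$ meets $\Delta_f$ and $\Delta$ transversely, and only over the interior of $\{f=s\}$. The proof of Lemma \ref{low} applies to $N\times L$ with $\beta=s-f$. It shows that $\G(N,\Delta_f)\to\G(N,\Delta)$ is an isomorphism modulo $T^\eta$, hence an isomorphism.

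For general $N$ and any $\sigma>0$, there is a graph $N'\sim_\sigma N$ transverse to $L$. So $\hom(N,\Cone(c_{f,s}))$ is killed by every $T^\sigma$. It vanishes by the argument of Lemma \ref{almost}.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
We have $c_{f,s}\circ c_{0,f}=T^s\id=0$, since $s\ge\hbar$. By Lemma \ref{ident} c, $c_{0,f}=0$ in $\D_\G/\mathcal N$. So $\iota$ is a split monomorphism there, and $T^{\epsilon/2}\id_{\Delta_f}$ factors through $C$.

Moreover $\Delta_f\cong L$ in this quotient. By Lemma \ref{ident} b, full faithfulness and induction on the number of cones, $C$ is isomorphic to a twisted complex over $\F$ with at most $2m$ layers. Using full faithfulness again, $T^{\epsilon/2}\id_L$ factors through this twisted complex in $\D_M$.

Choose representing sequences and apply \eqref{trace}. We obtain chains $\xi_k,\zeta_k$ in the bar complex of $\A_{p_k}$ over $\Lambda$, made of words of length at most $2m+1$, with
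\[
d\xi_k=T^{\epsilon/2}e_L+\zeta_k,\qquad\val(\xi_k)\ge-o(1),\qquad\val(\zeta_k)\ge\hbar-o(1).
\]
Here $d$ is the full differential. Curves of area $\ge2\hbar$ contribute only to $\zeta_k$.

Put $\nu_0=\epsilon/(8m+6)$, which is independent of $L$, and let $\nu(p)<\nu_0$. Fix $k$ so large that $\nu(p_k)<\nu(p)/2$, that $\xi_k$ has action $\le\nu(p)$, and that $\zeta_k$ has action $\le-\hbar+\nu(p)$.

The functor $\mathcal H:\A_{p_k}\to\A_p$ of (A2) induces a chain map of bar complexes, by splitting a word into subwords in all ways and applying $\mathcal H$ to each. This map fixes $e_L$, and it raises the action of our chains by at most $2(2m+1)\nu(p)$. Since $(4m+3)\nu(p)<\epsilon/2$, the chains
\[
\xi=T^{\epsilon/2}\mathcal H\xi_k,\qquad g=T^{\epsilon/2-\hbar}\mathcal H\zeta_k
\]
have action $\le0$. They lie in $\Q_p(L;\F)$ and satisfy $T^\epsilon e_L=d\xi+T^\hbar g$. \qed

\subsection{Proof of Theorem \ref{main}}\label{s:end}
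Theorem \ref{key} also holds in the graded setting: take the homogeneous component of its identity in the degree of $e_L$. What follows applies in both settings.

\emph{Point i.} If $\LL$ is retract approximable, inverting $T$ shows that any approximating family split-generates it.

Conversely, suppose that $\B$ split-generates $\LL$. Choose $M_0$ containing the members of $\LL$ in its interior. It suffices to treat $\epsilon<\min(\hbar,1)$. Take $\F$ and $\nu_0$ from Theorem \ref{key}, and decrease $\nu_0$ so that $C_0\nu_0<\epsilon/4$.

Given $L\in\LL$, a Hamiltonian isotopy of Hofer length $<\epsilon/4$ moves it to some $L'\subset M_0$ transverse to the members of $\F$. The family $\B$ also split-generates $L'$. The complex $\Q_p(L';\F)$ is a subcomplex of $\Q_p(L';\F\cup\B)$. So Theorem \ref{key} and Lemma \ref{nak} give $\dret(L',\langle\F\cup\B\rangle)\le\epsilon/2$ whenever $\nu(p)<\nu_0$. By (A3), $\dret(L,\langle\F\cup\B\rangle)<\epsilon$.

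\emph{Point ii.} Fix $K\in\LL$. In case (ex), take $M_0=\phi^{-t}(M)$, where $\phi$ is the Liouville flow and $t>0$ is so small that $M_0$ contains all members of $\LL$.

Every $L\in\LL$ is joined to $K$ by a Hamiltonian path of Lagrangians inside $M_0$. This is clear when $M$ is closed. In case (ex), apply $\phi^{-t}$ to any such path in $M$, and connect its ends to $K$ and $L$ by the Liouville flow. The result is a path of exact Lagrangians, hence Hamiltonian.

The family $\{K\}$ split-generates all Hamiltonian images of $K$. By point i, those contained in $M_0$ are retract $\epsilon$-approximated by a family $\F\ni K$ of $O(\epsilon^{-n})$ Hamiltonian images of $K$. Let $\nu(p)$ be small, independently of $L$. By (A3) we can subdivide the path as $K=L_0,\dots,L_m=L$ with $L_{i-1}\sim_{2\epsilon}L_i$. Each $T^{2\epsilon}\id_{L_i}$ factors through $\langle\F\rangle$. Lemma \ref{cancel} gives $\dint(L,\langle\F\rangle)\le36\epsilon$. Replacing $\epsilon$ by $\epsilon/37$ completes the proof. \qed

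\section{Applications}\label{s:cor}
It remains to prove Corollary \ref{examples}. Its first point follows from Theorem \ref{main} ii, since all equators are Hamiltonian isotopic. For the other points we need only exhibit finitely many split-generators. These are known; we explain how the known statements apply with our coefficients.

\subsection{Toric manifolds}
J.~Smith \cite[Theorem E]{Sm} proves the following. For a closed monotone toric manifold of minimal Chern number at least $2$, over a field of characteristic $2$, the real locus split-generates the ungraded monotone Fukaya category with disk count $0$. The case of $\mathbb RP^n\subset\mathbb CP^n$ is due to Tonkonog \cite{To}.

That category is defined with $T=1$. Since $M$ is simply connected and the Lagrangians are monotone, the area of a rigid polygon is determined by its corners and its index. After rescaling the generators, our operations are therefore $\lambda^{2-d}\mu_d$, where $\mu_d$ are the operations with $T=1$ and $\lambda$ is a fixed power of $T$. Split-generation is equivalent to exactness of $e_L$ in the bar complex \cite{Ab}. Rescaling each word according to its length shows that the factors $\lambda^{2-d}$ do not affect this condition. Point ii follows from Theorem \ref{main} i, with $K$ the real locus.

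\subsection{Surfaces}
For a Lagrangian sphere $V$, Seidel's exact triangle in the unfiltered derived category reads
\[
HF(V,L)\otimes V\xrightarrow{\ ev\ }L\xrightarrow{\ \theta_V\ }\tau_VL .
\]
See \cite[\S17]{Se} and \cite{BC}, and \cite[\S2]{AuS} for surfaces. The map $\theta_V$ is invertible modulo $\langle V\rangle$, and it induces zero on $HF(V,L)$.

In genus one, split-generation is contained in \cite[Theorem 1 iii]{ABC}. In genus $g\ge2$ we use the standard argument with Dehn twists, compare \cite{AuS}. Let $V_1,\dots,V_{2g}$ be a chain of curves whose complement is a disk, and put $\psi=\tau_{V_1}\cdots\tau_{V_{2g}}$.

By the chain relation, $\psi^{4g+2}$ is isotopic to the identity. Its flux is $\psi$-invariant, because it commutes with $\psi$. The classes $[V_i]$ form a basis of homology, so the Picard--Lefschetz formula shows that $\psi$ fixes no non-zero class. Thus $\psi^{4g+2}$ is Hamiltonian.

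For a non-contractible curve $L$, composing the maps $\theta_V$ along this word gives $\theta\in HF(L,L)\cong\Lambda[x]/(x^2)$. It is invertible modulo $\langle V_1,\dots,V_{2g}\rangle$. We show that $\theta$ itself is not invertible.

The chain fills the surface, so $L$ and some $V_i$ have lifts to the universal cover with linked ends. The intersection points of these lifts span a direct summand of odd rank in $CF(V_i,L)$. Hence $HF(V_i,L)\ne0$. Let $V$ be the first twist curve applied for which $HF(V,L)\ne0$. The preceding maps are isomorphisms, so $\theta$ induces zero on $HF(V,L)$ and is not invertible.

It follows that $\theta^2=0$. So $L$ vanishes modulo $\langle V_1,\dots,V_{2g}\rangle$, that is, the $V_i$ split-generate it. This proves point iii.

\subsection{Weinstein domains}
Giroux and Pardon \cite{GP} show that every Weinstein domain is deformation equivalent to the total space of a Lefschetz fibration over the disk. After rescaling the Liouville form, $W$ therefore embeds exactly in the interior of such a total space.

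Let $E$ be Seidel's double cover, branched along a fiber near the boundary, with its corners rounded \cite[\S18]{Se}. It contains two disjoint copies $W_\pm$ of $W$ and matching spheres $V_1,\dots,V_m$. By \cite[Lemma 18.15]{Se}, for every closed exact $L\subset W$ the product of the Dehn twists along these spheres takes the copy $L_+$ to a Lagrangian Hamiltonian isotopic to $L_-$. The same device is used in \cite{BC,ABC}.

The composite of the maps $\theta_V$ lies in $HF(L_+,L_-)=0$, and it is invertible modulo $\langle V_1,\dots,V_m\rangle$. So the spheres split-generate $L_+$. Point iv follows from Theorem \ref{main} i, applied in $E$ with $K=V_1$. \qed

\end{document}
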